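# Nonvanishing and abundance fail for cotangent bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth minimal threefold of general type whose cotangent bundle is pseudoeffective but which has no symmetric differentials. This disproves the nonvanishing conjecture of Höring and Peternell. Campana's abundance conjecture for cotangent bundles fails already in dimension two: we give a surface with $h^0(S^m\Omega)=m+1$ on which a fixed ample twist of $S^m\Omega$ has on the order of $m^{5/3}$ sections. In particular, the numerical dimension of a line bundle, measured by the growth of twisted sections, need not be an integer. We also realize the section ring of every line bundle on a blow-up of projective space at finitely many points as an algebra of symmetric differentials.

## 1. Introduction

We work over $\mathbb C$. For a smooth projective variety $X$, the algebra of symmetric differentials
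$$R(X)=\bigoplus_{m\ge0}H^0(X,S^m\Omega_X)$$
is the section ring of the tautological class $\zeta$ on $\mathbb P(\Omega_X)$. One calls $\Omega_X$ *pseudoeffective* if $\zeta$ is.

Sakai [Sa] began the classification of varieties by $R(X)$. Mistretta [Mi] showed, assuming the minimal model conjectures, that generic generation of some $S^m\Omega_X$ characterizes abelian varieties birationally among varieties of Kodaira dimension zero. The basic general question is whether $R(X)$ is governed by numerical data, as the canonical ring should be. Two conjectures assert that it is.

**Nonvanishing** (Höring–Peternell [HP2, Conjecture 1.1]). If $\Omega_X$ is pseudoeffective, then $H^0(X,S^m\Omega_X)\neq0$ for some $m>0$.

**Abundance** (Campana [Ca, §1]). One has $\kappa(\zeta)=\nu(\zeta)$. Here, for pseudoeffective $\zeta$, the number $\nu(\zeta)$ is the least integer $\nu$ such that $h^0(m\zeta+D)=O(m^\nu)$ for every divisor $D$.

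Both were stated for all $\Omega^p_X$. For $p=\dim X$ they are the classical conjectures of the minimal model program, whose proof was recently announced in [OAI]. We do not use that work.

The best previous results I know for $p=1$ are all positive.

- Nonvanishing holds for klt varieties with $K_X\equiv0$ that are smooth in codimension two (Höring–Peternell [HP1]).
- Nonvanishing holds for surfaces not of general type ([HP2], completed by Seo [Se]).
- Abundance holds for rationally connected varieties, for submanifolds of abelian varieties with ample normal bundle, and for smooth models of klt varieties with $c_1=0$ (Campana [Ca], building on [Sa]). The last class contains the resolved torus quotients studied in [Mi].

We disprove both conjectures.

**Theorem A.** *There is a simply connected smooth projective threefold $X$, with $K_X$ nef and big, such that $\Omega_X$ is pseudoeffective and*
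$$H^0(X,S^m\Omega_X)=0\qquad\text{for all }m>0.$$
*Nonvanishing fails in every dimension at least $3$. It fails for manifolds with ample canonical bundle in every dimension at least $5$.*

**Theorem B.** *There is a smooth projective surface $Y$, with $K_Y$ ample and $\Omega_Y$ generically generated, such that $h^0(Y,S^m\Omega_Y)=m+1$ for all $m\geq0$, while*
$$c\,m^{5/3}\le h^0(Y,S^m\Omega_Y\otimes L)\le C\,m^{5/3}\qquad(m\gg0).$$
*The upper bound holds for every line bundle $L$. The lower bound holds whenever $L-2K_Y$ is effective. The positive constants depend on $L$.*

Thus $\kappa(\zeta)=1$ and $\nu(\zeta)=2$, so abundance fails in the lowest possible dimension.

Theorem B also says that $h^0(m\zeta+D)\asymp m^{5/3}$ for every sufficiently ample $D$ on the threefold $\mathbb P(\Omega_Y)$. Fractional growth of this kind was discovered by Lesieutre [Le]; see also [CP, FLT]. All earlier examples known to me are irrational $\mathbb R$-divisors, whereas $\zeta$ is Cartier.

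**Theorem C.** *Let $\Lambda_1,\dots,\Lambda_s\subset\mathbb P^r$ be nonempty proper linear subspaces. Let $d\ge1$ and $0\le\mu_i\le d$ be integers. There is a simply connected smooth projective variety $X$ of general type with*
$$R(X)\cong\bigoplus_{j\ge0}\{f\in\mathbb C[x_0,\dots,x_r]_{dj}:\ \operatorname{mult}_{\Lambda_i}f\ge\mu_ij\ \text{ for all }i\},$$
*the $j$-th summand being placed in degree $3dj$.*

Up to the scaling of degrees, these rings include the section rings of all line bundles on blow-ups of $\mathbb P^r$ at finitely many points.

Theorems A and C grow out of the local computation in [Mi, §5]. There, constant symmetric differentials acquire poles on the resolution of a scalar quotient singularity. We prescribe the jets of a map to an abelian variety at the fixed points, so that regularity on the resolution becomes a vanishing condition of our choice. Theorem B is proved independently in §4. Nonvanishing for surfaces of general type remains open.

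## 2. Prescribing the algebra of symmetric differentials

Let $\omega=e^{2\pi i/3}$ and $n\ge3$. Put $A=(\mathbb C/\mathbb Z[\omega])^n$ and $W=H^0(A,\Omega_A)$.

A *monomial valuation* on $S^\bullet W$ will mean the following. Choose a basis $\xi_1,\dots,\xi_n$ of $W$ and integers $k_1,\dots,k_n\ge0$ with $k_n=0$, and put
$$v\Big(\sum c_\alpha\xi^\alpha\Big)=\min\{k\cdot\alpha: c_\alpha\ne0\}.$$
Different valuations may use different bases.

**Proposition 2.1.** *Let $v_1,\dots,v_s$ be monomial valuations, with $1\le s\le3^n$. There are a simply connected smooth projective $n$-fold $X$ of general type and an effective divisor $F$ on $X$ such that, for all $b\ge0$,*
$$H^0\big(X,S^{3m}\Omega_X(bF)\big)=\{P\in S^{3m}W:\ v_j(P)\ge2m-b\ \text{ for all }j\},$$
*and $H^0(X,S^l\Omega_X(bF))=0$ if $3\nmid l$. These identifications respect multiplication. If $n=3$, then $K_X$ is nef.*

*Proof.* **Step 1: construction.** Let $M=A\times(\mathbb P^1)^{n-1}$, with affine coordinates $u_1,\dots,u_{n-1}$ on the projective lines. The group $G=\langle\omega\rangle$ acts by $(z,u)\mapsto(\omega z,\omega u)$. Its fixed points are the pairs $(a,\epsilon)$ with $a\in A^G$ and $\epsilon\in\{0,\infty\}^{n-1}$.

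The set $A^G$ has $3^n$ elements. Assign one of the $v_j$ to each $a\in A^G$, using every $v_j$ at least once. Near $a$, write $\xi_i,k_i$ for the data of the assigned valuation. Take linear coordinates $z_i$ centred at $a$ with $dz_i=\xi_i$. Fix an integer $J$ larger than all the numbers $3k_i+1$ that occur.

Let $q:M\to M/G$ be the quotient, and let $B$ be a sufficiently high power of an ample line bundle on $M/G$. Put $D_i=\{u_i=0\}$ and $L_i=\mathcal O(D_i)\otimes q^*B$, with its natural linearization. We may assume that the $L_i$ and $K_M+\sum L_i$ are ample.

At each fixed point $p=(a,\epsilon)$, let $\beta$ be the pullback of a local generator of $B$. We prescribe the following invariant jet of a section of $L_i$, modulo $\mathfrak m_p^JL_i$:
$$s_i\equiv\begin{cases}(z_i-u_i^{3k_i+1})\,u_i^{-1}\beta&\text{if }\epsilon_i=0,\\ \beta&\text{if }\epsilon_i=\infty.\end{cases}$$

The functor $(q_*\,\cdot\,)^G$ is exact. By Serre's theorems on $M/G$, there are therefore invariant global sections with these jets. Moreover, the invariant sections with zero jets generate $L_i$ on $M\setminus M^G$, where $q$ is étale.

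Choose $s_1,\dots,s_{n-1}$ general with the prescribed jets. Their zero divisors are smooth and meet transversally. This follows from Bertini's theorem away from $M^G$, and from the prescribed jets at $M^G$. So
$$V=\{s_1=\dots=s_{n-1}=0\}$$
is a smooth $G$-invariant $n$-fold with ample canonical bundle. By the Lefschetz theorem, $V$ is connected and $\pi_1(V)=\pi_1(A)$.

The fixed points of $V$ are exactly the points $(a,0)$. At such a point, $u_1,\dots,u_{n-1}$ and $u_n:=z_n$ are coordinates on $V$. The group acts on them by scalars, and
$$z_i\equiv u_i^{3k_i+1}\pmod{\mathfrak m^J}\qquad(1\le i\le n).\tag{2.1}$$

Let $\widetilde V\to V$ be the blow-up of the fixed points, with exceptional divisor $\widetilde F$. The group fixes $\widetilde F$ pointwise and acts freely elsewhere. Hence $X=\widetilde V/G$ is smooth. Let $F$ be the reduced image of $\widetilde F$.

By the ramification formula, the pullback of $K_X$ to $\widetilde V$ is the pullback of $K_V$ plus $(n-3)\widetilde F$. So $K_X$ is big, and it is nef if $n=3$.

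**Step 2: the fundamental group.** The variety $X$ is the quotient of the simply connected manifold $\widetilde V\times_A\mathbb C^n$ by $\mathbb Z[\omega]^n\rtimes G$. This group is generated by the elements $z\mapsto\omega z+\lambda$. Each of these fixes a point of $\mathbb C^n$ lying over $A^G$, and hence a point of $\widetilde V\times_A\mathbb C^n$.

By Armstrong's theorem [Ar], the quotient of a simply connected manifold by a properly discontinuous group generated by elements with fixed points is simply connected. So $\pi_1(X)=1$.

**Step 3: $R(V)=S^\bullet W$.** This is a standard type of argument; compare [Sa, BR, De]. The conormal bundle $\mathcal N^*=\bigoplus L_i^{-1}|_V$ gives an exact Koszul complex
$$0\to T_{n-1}\to\dots\to T_1\to S^l\Omega_M|_V\to S^l\Omega_V\to0,\qquad T_i=\textstyle\bigwedge^i\mathcal N^*\otimes S^{l-i}\Omega_M|_V.$$
We have $\Omega_M=(W\otimes\mathcal O)\oplus\bigoplus\mathcal O(-2D_i)$, and the $D_i$ are nef. So each $T_i$ is a sum of duals of ample line bundles. Kodaira vanishing gives $H^j(V,T_i)=0$ for $j\le n-1$. Therefore
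$$H^0(V,S^l\Omega_V)=H^0(V,S^l\Omega_M|_V).$$
The right side is $S^lW$, because every other line bundle summand has negative degree with respect to $L_1|_V$.

**Step 4: orders along $F$.** By Hartogs' theorem and Step 3, the sections of $S^l\Omega_X$ on $X\setminus F$ are the elements of $(S^lW)^G$. This space is $S^lW$ if $3\mid l$, and zero otherwise.

It remains to show that a nonzero $P\in S^{3m}W$ has order exactly $v(P)-2m$ along the component of $F$ over $(a,0)$, where $v$ is the valuation assigned to $a$.

Use the coordinates $t=u_n^3$ and $w_i=u_i/u_n$ $(i<n)$ on $X$, and put $w_n=1$. The function $z_i/u_n$ is invariant. By (2.1),
$$z_i=u_nt^{k_i}h_i(t,w),\qquad h_i(0,w)=w_i^{3k_i+1},$$
with $h_i$ holomorphic. Differentiating gives
$$\xi_i=u_n^{-2}t^{k_i}\eta_i,\qquad \eta_i=(k_i+\tfrac13)h_i\,dt+t\,dh_i.$$
Thus $P=\sum c_\alpha\xi^\alpha$ equals $\sum c_\alpha t^{k\cdot\alpha-2m}\eta^\alpha$. It follows that $t^{2m-v(P)}P$ is holomorphic. Its value along $t=0$, as a section of $S^{3m}\Omega_X|_F$, is
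$$\sum_{k\cdot\alpha=v(P)}c_\alpha\prod_i\big((k_i+\tfrac13)w_i^{3k_i+1}\big)^{\alpha_i}\,dt^{3m}.$$
Distinct $\alpha$ of total degree $3m$ give distinct monomials in $w$. So this value is nonzero. ∎

## 3. Proofs of Theorems A and C

The next lemma is a variant of Nagata's theorem on sixteen points [Na]. The proof follows his idea of moving the points onto a curve.

**Lemma 3.1.** *Let $p_1,\dots,p_8\in\mathbb P^2$ be general, and let $q_1,\dots,q_4$ be very general. For $m\ge1$, no curve of degree $6m$ has multiplicity at least $2m$ at every $p_i$ and at least $m$ at every $q_i$.*

*Proof.* Let $S$ be the del Pezzo surface obtained by blowing up the $p_i$, and let $\Gamma\in|-2K_S|$ be smooth. Then $\Gamma$ has genus $2$. Its normal bundle $\mathcal N$ has degree $4$ and $h^0(\mathcal N)=3$.

Fix $m$. Consider the quadruples in $S^4$ at which some member of $|m\Gamma|$ has multiplicity at least $m$. They form a closed set, and it suffices to show that this set is proper. Suppose it is all of $S^4$.

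Choose distinct $c_1,\dots,c_4\in\Gamma$ such that $\mathcal N(-\sum c_i)$ is not torsion. Since $h^0(\mathcal N)<4$, we can choose $e_i\in\mathcal N_{c_i}$ which are not the values of a global section of $\mathcal N$. Take holomorphic arcs $q_i(t)$ in $S$ with $q_i(0)=c_i$ and normal velocity $e_i$.

The multiplicity conditions are linear. So, near $t=0$, there is a nonzero holomorphic family $f_t\in H^0(S,m\Gamma)$ with multiplicity at least $m$ at each $q_i(t)$.

Pass to the deformation to the normal cone of $\Gamma$. That is, substitute $ty$ for the equation of $\Gamma$, divide $f_t$ by the highest possible power of $t$, and set $t=0$. We obtain a nonzero polynomial on the total space of $\mathcal N$,
$$g=\sum_{j=0}^d a_jy^j,\qquad a_j\in H^0(\Gamma,\mathcal N^{m-j}),\quad a_d\neq0.$$
By semicontinuity, $g$ has multiplicity at least $m$ at each $(c_i,e_i)$.

Since $\deg\mathcal N>0$, we have $d\le m$. Differentiating $d$ times in $y$ shows that $a_d$ vanishes to order at least $m-d$ at each $c_i$. As $\mathcal N(-\sum c_i)$ has degree zero and is not torsion, this forces $d=m$.

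Normalize $a_m=1$. On the fibre over $c_i$ we then have $g=(y-e_i)^m$. So the section $-a_{m-1}/m$ of $\mathcal N$ takes the values $e_i$, a contradiction. ∎

**Proof of Theorem A.** Take $n=3$, and view $S^\bullet W$ as the coordinate ring of $\mathbb P^2$. The weights $(k,k,0)$ give $k$ times the multiplicity at a point. Apply Proposition 2.1 to the twelve valuations $2\operatorname{mult}_{p_i}$ and $4\operatorname{mult}_{q_i}$.

A symmetric differential of positive degree on $X$ is then a form $P$ of degree $3m$ with
$$\operatorname{mult}_{p_i}P\ge m,\qquad \operatorname{mult}_{q_i}P\ge m/2.$$
Lemma 3.1, applied to $P^2$, gives $P=0$.

On the other hand, $H^0(S^{6j}\Omega_X(4F))$ consists of the forms of degree $6j$ with multiplicity at least $2j-2$ at the $p_i$ and at least $j-1$ at the $q_i$. Its dimension is at least
$$\binom{6j+2}2-8\binom{2j-1}2-4\binom j2=35j-7.$$
So $\zeta+\frac{2}{3j}F$ is $\mathbb Q$-effective for every $j\geq1$, where $F$ is pulled back to $\mathbb P(\Omega_X)$. Hence $\zeta$ is pseudoeffective.

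The twisted sections pull back to any smooth projective variety mapping onto $X$, so its cotangent bundle is also pseudoeffective. The products $X\times\mathbb P^r$ therefore give counterexamples in all higher dimensions.

Finally, let $r\ge3$ and let $X'\subset X\times\mathbb P^r$ be a general sufficiently ample hypersurface. Then $K_{X'}$ is ample. All fibres of $f:X'\to X$ are reduced hypersurfaces, since nonreduced forms of high degree have codimension greater than $3$.

The smooth fibres have dimension at least $2$, so they have no symmetric differentials [Sa]. Over the open set $U$ of smooth fibres, $S^m\Omega_{X'}$ is filtered with quotients $f^*S^{m-j}\Omega_X\otimes S^j\Omega_{X'/X}$. Hence every symmetric differential on $X'$ comes from one on $U$. The latter extends to $X$, because $f$ has local analytic sections everywhere. So $R(X')=R(X)=\mathbb C$. ∎

**Proof of Theorem C.** Choose $n\ge r+1+2d$ with $3^n\ge1+2d+s$. Choose a basis of $W$ containing $x_0,\dots,x_r,y_1,\dots,y_{2d}$. Apply Proposition 2.1 to the following valuations, in which all unspecified weights are zero:

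1. weight $2$ on every $x_i$;
2. for each $l$, weight $2d$ on $y_l$;
3. for each $i$, after a linear change of the $x$'s, weight $1$ on the coordinates defining $\Lambda_i$ and weight $2d-\mu_i$ on $y_1$.

Let $P\ne0$ have degree $3m$. The conditions from (1) and (2) say that each monomial of $P$ has degree at least $m$ in the $x$'s and at least $m/d$ in every $y_l$. These bounds add up to $3m$. So they hold exactly when $m=dj$ and
$$P=(y_1\cdots y_{2d})^jf(x),\qquad\deg f=dj.$$
The condition from (3) then reads $\operatorname{mult}_{\Lambda_i}f+(2d-\mu_i)j\ge2dj$, which is the required one. ∎

## 4. Proof of Theorem B

### 4.1. The surface

Now let $A$ be any abelian surface and $W=H^0(A,\Omega_A)$. Choose very ample $H_1,H_2$ whose difference is numerically trivial but not torsion. Let $B_i=\{f_i=0\}\in|4H_i|$ be general. Let
$$\pi:Y=\{u_1^2=f_1,\ u_2^2=f_2\}\to A$$
be the bidouble cover, where $u_i$ is a section of $\pi^*(2H_i)$.

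The surface $Y$ is smooth. The curves $R_i=\{u_i=0\}$ are smooth, ample and numerically equivalent, and $K_Y=R_1+R_2$ is ample. They meet transversally in $N=R_1R_2=R_i^2\ge2$ points, which we call *nodes*. The space $W$ generates $\Omega_Y$ away from $R_1\cup R_2$.

At each node, the conormal lines of $B_1$ and $B_2$ are two lines in $W$. *These $2N$ lines are pairwise distinct.* Indeed, $|4H_i|$ separates $1$-jets at any two points. So a coincidence at two given points imposes five conditions on $(f_1,f_2)$, while the two points have only four parameters.

Put $\mathcal S=\mathcal O_Y\otimes S^\bullet W$ and $\mathcal T=S^\bullet\Omega_Y$, with graded pieces $\mathcal S_m$ and $\mathcal T_m$. In local trivializations, let $g_i=\pi^*df_i=2u_i\,du_i\in\mathcal S_1$. Then
$$\mathcal T=\mathcal S[g_1/u_1,\ g_2/u_2].$$
We regard sections of $\mathcal T$ as meromorphic sections of $\mathcal S$. *All pole orders below are meant in this sense*, and a zero counts as a pole of negative order.

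Use local analytic coordinates that include $u_i$, and use $(u_1,u_2)$ at a node. Let $\bar g_i=g_i|_{u_i=0}$, extended independently of $u_i$. We may replace $g_i$ by $\bar g_i$ in the description of $\mathcal T$. This gives the following property.

**(D)** *For $c\ge0$, the coefficient of $u_i^{-c}$ in a local section of $\mathcal T$ is divisible by $\bar g_i^{\,c}$.*

Along $R_i$, the form $g_i$ spans a subbundle $\mathcal O_{R_i}(-2R_i)\subset\mathcal O_{R_i}\otimes W$. Put $\mathcal T_m(a,b)=\mathcal T_m\cap\mathcal S_m(aR_1+bR_2)$. For $a\ge1$, taking the leading coefficient along $R_1$ and dividing by $g_1^a$ gives an injection
$$\mathcal T_m(a,b)/\mathcal T_m(a-1,b)\hookrightarrow S^{m-a}W\otimes\mathcal O_{R_1}(bR_2-aR_1).\tag{4.1}$$
There is a symmetric injection along $R_2$.

Suppose a global section of $\mathcal T_m$ has maximal pole order $a\ge1$, say along $R_1$. By (4.1), the degree zero bundle $\mathcal O_{R_1}(a(R_2-R_1))$ has a nonzero section. This is impossible, because $H_1-H_2$ is not torsion and $\operatorname{Pic}^0A\to\operatorname{Pic}^0R_1$ has finite kernel. Hence
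$$H^0(Y,S^m\Omega_Y)=S^mW,$$
which has dimension $m+1$.

### 4.2. The lower bound

It suffices to treat $L=2K_Y$. We find a subsheaf of $\mathcal T_m\otimes L$ with large Euler characteristic and no $H^2$.

Let $\Theta\in S^{2N}W$ be the product of generators of the $2N$ conormal lines. For $m\geq 8N$, put $\lambda=\lfloor(m/8N)^{1/3}\rfloor$ and
$$\mathcal P=\sum_{l\ge0}\Theta^{\lambda l}\,\mathcal S(lR_1+lR_2),\qquad\mathcal G(a,b)=\mathcal T_m(a,b)\cap\mathcal P.$$

**Lemma 4.1.** *Let $1\le a\le\lambda^2$ and $b\in\{a-1,a\}$, and put $m'=m-a-2N\lambda a$. Then (4.1) identifies $\mathcal G(a,b)/\mathcal G(a-1,b)$ with a subsheaf of colength at most $N\lambda^3$ in*
$$\Theta^{\lambda a}S^{m'}W\otimes\mathcal O_{R_1}(bR_2-aR_1).$$

*Proof.* The coefficient of $u_1^{-a}$ in a section of $\mathcal P$ is divisible by $\Theta^{\lambda a}$. At a general point of $R_1$, the forms $g_1$ and $\Theta$ are coprime. This proves the containment. Away from the nodes, the sections $(g_1/u_1)^a\Theta^{\lambda a}Q$ with $Q\in \mathcal S_{m'}$ give equality.

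At a node, let $\theta\in W$ be the value of $g_2$. Then $\theta$ divides $\Theta$, and $\bar g_2\in\theta+u_1\mathcal S_1$. For $0\le c\le b$, put $e=\max(\lambda c,\lambda a-c)$ and consider
$$(g_1/u_1)^a\,(\bar g_2/u_2)^c\,(\Theta/\theta)^{\lambda a}\,\theta^e\,Q,$$
where $Q\in S^\bullet W$ makes the total degree $m$. This is a section of $\mathcal T_m(a,b)$.

It also lies in $\mathcal P$. To see this, expand $\bar g_2^{\,c}$ into terms divisible by $u_1^i\theta^{c-i}$, for $0\le i\le c$. The $i$-th resulting term has both pole orders at most $l=\max(a-i,c)\le a$. It is divisible by $\Theta^{\lambda l}$, since $e+c-i\ge\max(\lambda a-i,\lambda c)\geq\lambda l$.

The image of this section under (4.1) is
$$u_2^{-c}\,\Theta^{\lambda a}\theta^{\delta_c}Q,\qquad\delta_c=\max\big(0,(\lambda+1)c-\lambda a\big).$$
Since $\delta_0=0$, the colength at the node is at most $\sum_{c=1}^b\delta_c$. Each $\delta_c$ is at most $a\le\lambda^2$, and at most $\lceil a/(\lambda+1)\rceil\le\lambda$ of them are nonzero. ∎

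By adjunction, $\chi(\mathcal O_{R_1})=-3N/2$. The line bundle $L(bR_2-aR_1)|_{R_1}$ has degree at least $3N$, so its Euler characteristic is at least $1$. After twisting by $L$, the quotient in Lemma 4.1 therefore has Euler characteristic at least
$$m'+1-N\lambda^3\ge m-4N\lambda^3\ge m/2.$$
The same holds with the two curves exchanged.

Now consider the chain
$$\mathcal S_m=\mathcal G(0,0)\subset\mathcal G(1,0)\subset\mathcal G(1,1)\subset\mathcal G(2,1)\subset\dots\subset\mathcal G(\lambda^2,\lambda^2)=:\mathcal G.$$
It has $2\lambda^2$ steps, and each quotient is supported on a curve. By Kodaira vanishing, $\mathcal S_m\otimes L$ has no higher cohomology. Hence $H^2(\mathcal G\otimes L)=0$, and
$$h^0(S^m\Omega_Y\otimes L)\ge\chi(\mathcal G\otimes L)\ge\lambda^2m.$$
This is the required lower bound.

### 4.3. The upper bound

Fix any line bundle $L$. All constants below depend only on $Y$ and $L$.

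When $|a-b|\le1$, the line bundles in (4.1) have bounded degree. Filtering as above therefore gives
$$h^0(\mathcal T_m(k,k)\otimes L)=O\big((m+1)(k+1)\big).$$
So the next lemma completes the proof of Theorem B.

**Lemma 4.2.** *If $m\geq1$ and $\sigma\in H^0(\mathcal T_m\otimes L)$ has maximal pole order $k\geq 1$, then $k^{3/2}=O(m)$.*

*Proof.* By symmetry, assume that $\sigma$ has pole order $k$ along $R_2$ and pole order $k_1\le k$ along $R_1$. We may also assume $m\le k^{3/2}/2$. Put $\rho=\sqrt k>1$.

**Step 1: two convex functions.** Fix a node $o$. Choose a basis $\theta,\eta$ of $W$ with $\theta$ conormal to $B_2$ at $o$. Put $\tau=\theta/\eta$ and write
$$\sigma/\eta^m=\sum_{i=0}^m\sigma_i\tau^i.$$
The $\sigma_i$ are meromorphic sections of $L$, with poles only along $R_1\cup R_2$. For $r\ge\rho$ and $l=1,2$, define
$$\varphi_l(r)=\max_{\sigma_i\ne0}\big(r\cdot\operatorname{pole}_{R_l}(\sigma_i)-i\big),\qquad\Delta=\varphi_2-\varphi_1.$$

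The $\varphi_l$ are convex and piecewise linear. Outside a finite set of values of $r$, which we exclude, each maximum is attained at a single index. Write
$$\varphi_1(r)=ra-j,\qquad\varphi_2(r)=rb-j',$$
where $j,j'$ are these indices. The slopes $a=a(r)$ and $b=b(r)$ are nondecreasing. Since all indices lie in $[0,m]$,
$$k_1-m/\rho\le a\le k_1,\qquad k/2\le k-m/\rho\le b\le k.\tag{4.2}$$

Let $\ell=(u_1^a\sigma_j)|_{R_1}$ and $\ell'=(u_2^b\sigma_{j'})|_{R_2}$. At a node $p$, let $b_p$ be the pole order of $\ell$ and $a_p$ the pole order of $\ell'$.

**Step 2: degrees on the two curves.** Let $\gamma_l$ be the value of $(g_l/\eta)|_{R_l}$ at $\tau=0$. It is a section of $\mathcal O_{R_l}(2R_l)$. Since the conormal lines are distinct, $\gamma_1$ vanishes at no node. The only node where $\gamma_2$ vanishes is $o$, say to order $e\ge1$.

By maximality, the coefficient of $u_1^{-a}$ in $\sigma/\eta^m$ has lowest $\tau$-term $\ell\tau^j$. By (D), $\ell/\gamma_1^a$ is therefore holomorphic away from the nodes; this is trivial when $a\le0$. It is a nonzero meromorphic section of $L(-aR_1)|_{R_1}$. The same reasoning applies to $\ell'/\gamma_2^b$.

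Put $\alpha=L\cdot R_1=L\cdot R_2$. Taking degrees gives
$$\sum_p(b_p-a)\ge-\alpha,\qquad eb+\sum_p(a_p-b)\ge-\alpha.\tag{4.3}$$

**Step 3: inequalities at the nodes.** The monomial $u_1^{-a}u_2^{-b_p}$ occurs in the expansion of $\sigma_j$ at $p$. Similarly, $u_1^{-a_p}u_2^{-b}$ occurs in $\sigma_{j'}$. Hence, for every $s\geq\rho$,
$$sb_p-j\le\varphi_2(s),\qquad ra_p-j'\le\varphi_1(r).\tag{4.4}$$
At the node $o$ we claim that
$$rb_o-j+b_o\le\varphi_2(r),\qquad r(a_o+eb)-j'\le\varphi_1(r)+b.\tag{4.5}$$

Let $\phi_c\in\mathbb C((u_1))[\tau]$ be the coefficient of $u_2^{-c}$ in $\sigma/\eta^m$ at $o$. By (D), for $c\ge0$ we have
$$\phi_c=(\tau-\psi)^c\chi_c,$$
where $\psi=\psi(u_1)$ has order $e$ and $\chi_c\in\mathbb C((u_1))[\tau]$. Let $w$ be the monomial valuation with $w(u_1)=r$ and $w(\tau)=1$. Then $w(\phi_c)\ge-\varphi_1(r)$. Since $r>1$, the initial form of $\tau-\psi$ is $\tau$.

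The first inequality in (4.5) follows from (4.4) if $b_o<0$. Suppose $b_o\ge0$. The initial form of $\phi_{b_o}$ is a nonzero multiple of $u_1^{-a}\tau^j$. So $\chi_{b_o}$ contains the monomial $u_1^{-a}\tau^{j-b_o}$, and
$$\operatorname{ord}_\tau\phi_{b_o}=\operatorname{ord}_\tau\chi_{b_o}\le j-b_o.$$
Thus some $\sigma_i$ with $i\le j-b_o$ has pole order at least $b_o$ along $R_2$. This gives the first inequality.

For the second, the lowest $\tau$-term of $\phi_b$ is $\ell'\tau^{j'}$. So $\chi_b$ contains the monomial $u_1^{-a_o-eb}\tau^{j'}$. It follows that
$$-\varphi_1(r)\le w(\phi_b)\le b-r(a_o+eb)+j',$$
as claimed.

**Step 4: estimates at one value of $r$.** Insert the first inequality of (4.4), with $s=r$, into the first inequality of (4.3). Insert the second inequalities of (4.4) (for $p\neq o$) and (4.5) into the second inequality of (4.3). We obtain
$$-\alpha r\le N\Delta(r)\le b(r)+\alpha r.\tag{4.6}$$
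In particular $\Delta=O(k)$ on $[\rho,3\rho]$. On this interval, (4.3) and (4.4) also give
$$b_o\ge a-\alpha-(N-1)\Delta(r)/r\ge a-O(\rho).\tag{4.7}$$

**Step 5: comparing two values.** Let $r\in[\rho,2\rho]$ and $s=r+h$, where $0<h\le\rho$. The implied constants below do not depend on $h$. The numbers $b_p$ and $j$ are those attached to $r$.

Convexity gives $\varphi_1(s)-(sa(r)-j)\le h\,(a(s)-a(r))$. So for $p\ne o$, (4.4) and (4.6) yield
$$b_p-a(r)\le\frac{b(s)}{Ns}+\frac hs\big(a(s)-a(r)\big)+O(1).$$
At $o$, we use (4.5), (4.6), (4.7) and $b(r)\le b(s)$ to get
$$b_o-a(r)\le\frac{b(s)}{Nr}-\frac{a(r)}r+O(1).$$
Add these $N$ inequalities, apply (4.3), and multiply by $r$. Since $\Delta'(s)=b(s)-a(s)$, the result is
$$\frac{N-1}N\cdot\frac{h\,b(s)}s\le\Delta'(s)+(Nh+1)\big(a(s)-a(r)\big)+O(\rho).$$

The left side is at least $hk/(12\rho)$. Integrate over $r\in[\rho,2\rho]$. The integral of $\Delta'(r+h)$ is $O(k)$ by (4.6). By (4.2),
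$$\int_\rho^{2\rho}\big(a(r+h)-a(r)\big)\,dr=\int_{2\rho}^{2\rho+h}a-\int_\rho^{\rho+h}a\le\frac{hm}\rho.$$
Hence there is a constant $C_0\geq1$, independent of $h$, such that
$$\frac{hk}{12}\le C_0k+(Nh+1)\frac{hm}{\sqrt k}.$$

Take $h=24C_0$. If $k<h^2$, there is nothing to prove. Otherwise $h\le\rho$, and the last inequality gives $k^{3/2}\le24(Nh+1)\,m$. ∎
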